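# Complete short-time expansions of hypoelliptic heat kernels in the presence of abnormal minimizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Inahama and Taniguchi proved a complete short-time expansion of a hypoelliptic heat kernel when the energy minimizers are non-abnormal and form a Morse–Bott manifold. For analytic coefficients we replace all these assumptions by a one-sided Lipschitz condition on the squared distance. In particular, on an analytic step-two structure the heat kernel has a complete, non-trivial expansion at every pair of points. For smooth coefficients we extend their theorem to abnormal minimizers that do not satisfy the Goh condition. The corank then appears in the exponent.

## 1. Results

### Setting

We work in either of the two settings of Inahama–Taniguchi [IT].

- $\mathcal M=\mathbb R^d$, $\mathcal N=\mathbb R^n$, $\Pi$ is the projection, and $V_0,\dots,V_r$ are smooth vector fields with bounded derivatives of every order $\ge1$.
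- $\Pi:\mathcal M\to\mathcal N$ is a submersion of compact connected manifolds, and the $V_i$ are smooth vector fields on $\mathcal M$. Here $\dim\mathcal N=n$, and $\mathcal N$ carries a Riemannian metric and a smooth volume.

Fix $x\in\mathcal M$. Let $\Sigma$ be the smallest set containing $V_1,\dots,V_r$ and stable under brackets with $V_0,\dots,V_r$. We always assume the Hörmander condition of [IT]:

**(H)** Either $\Sigma(x)$ spans $T_x\mathcal M$, or finitely many elements of $\Sigma$ have projections that span $T\mathcal N$ uniformly on $\mathcal M$.

Throughout, $t=\varepsilon^2$ and
$$dX^\varepsilon_s=\varepsilon\sum_{i=1}^rV_i(X_s^\varepsilon)\circ dw^i_s+tV_0(X_s^\varepsilon)\,ds,\qquad X_0^\varepsilon=x .$$
Let $p_t$ be the density of $Y^\varepsilon=\Pi X_1^\varepsilon$. When $\Pi=\mathrm{id}$, this is the heat kernel of $\mathcal L=\frac12\sum V_i^2+V_0$.

For $h$ in the Cameron–Martin space $\mathcal H$, let $\phi_s(h)$ solve $d\phi=\sum_{i\ge1}V_i(\phi)\,dh^i$ with $\phi_0=x$. Let $J_s$ be its Jacobian and put $\psi(h)=\Pi\phi_1(h)$. Fix $a\in\psi(\mathcal H)$ and set
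$$I=\min\{\tfrac12\|h\|^2:\psi(h)=a\}.$$
Let $\mathcal K$ be the set of minimizers.

The *corank* $\kappa(h)$ is the codimension of the image of $D\psi(h)$, and $h$ is *abnormal* if $\kappa(h)>0$. A *multiplier* of $h$ is a covector $q$ with $\langle h,\cdot\rangle=q\cdot D\psi(h)$. We call $h$ *Goh* if some covector $\eta\neq0$ satisfies
$$\eta\cdot D\psi(h)=0,\qquad \eta\cdot d\Pi\,J_1J_s^{-1}[V_i,V_j](\phi_s)=0\quad(0\le s\le1,\ 1\le i,j\le r).$$
Non-abnormal controls are not Goh. In *step two*, meaning that the $V_i$ and $[V_i,V_j]$ with $i,j\ge1$ span $T\mathcal M$, no control is Goh, although abnormal minimizers may exist.

### Previous results

Ben Arous [BA1] obtained the complete expansion outside the cut locus. Following [TW] and [KS2], the main result of [IT] (Theorems 2.2 and 2.5) is
$$p_t(a)\sim e^{-I/t}\,t^{-(n+n')/2}(c_0+c_2t+c_4t^2+\cdots),$$
together with a weighted version, under three assumptions:

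- **(B1)** No minimizer is abnormal.
- **(B2)** $\mathcal K$ is a compact submanifold of $\mathcal H$ of dimension $n'$.
- **(B3)** The Hessian of the energy on $\psi^{-1}(a)$ is positive transversally to $\mathcal K$.

Barilari–Boscain–Neel [BBN] and Neel–Sacchelli [NS] dispense with (B2) and (B3) on sub-Riemannian manifolds. They reduce the heat kernel to a Laplace integral, which has a complete expansion in powers and logarithms when its phase is analytic [NS]. They require that no minimizer contain even an abnormal segment.

To my knowledge, precise asymptotics at abnormal minimizers were known only on the diagonal [BA2, CHT] and in models with explicit kernels. An example is the free step-two group with three generators, treated by Li–Mao–Zhang [LMZ]. For general sub-Riemannian structures one had Léandre's limit $t\log p_t\to-I$ [Le] and Gaussian bounds, with a loss in the exponent of the lower bound.

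### New results

Borrowing Clarke's term, we call $a$ *calm* if there is $R_0$ such that
$$\tfrac12\|h\|^2+R_0\operatorname{dist}(\psi(h),a)\ge I\qquad\text{for all }h\in\mathcal H. \tag{1.1}$$

**Theorem A.** *Suppose that $\mathcal M,\mathcal N,\Pi$ and the $V_i$ are real-analytic, and that $a$ is calm. Then there are rational numbers $\alpha_j\uparrow\infty$ and polynomials $Q_j$ such that, for every $k$,*
$$e^{I/t}p_t(a)=\sum_{j\le k}t^{\alpha_j}Q_j(\log t)+o(t^{\alpha_k})\qquad(t\downarrow0).$$

Nothing else is assumed about the minimizers. The next two theorems need only smooth coefficients.

**Theorem B.** *(i) If no minimizer is Goh, then $a$ is calm.*

*(ii) If $a$ is calm and $h\in\mathcal K$ is not Goh, then there is $c>0$ such that $p_t(a)\ge c\,t^{-(n+\kappa(h))/2}e^{-I/t}$ for small $t$.*

**Corollary.** *Suppose the data are analytic and no minimizer is Goh. Then the expansion of Theorem A holds, and*
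$$p_t(a)=(c+o(1))\,t^{-\alpha}|\log t|^{m}e^{-I/t},$$
*where $c>0$, $m\ge0$ is an integer, and $\alpha\ge\frac12(n+\max_{\mathcal K}\kappa)$ is rational. This applies to every pair of points of every step-two Carnot group, and of every compact analytic step-two structure with any analytic drift.*

For the last theorem, let $G^\varepsilon\in\mathbb D_\infty$ be a weight satisfying condition (C1) of [IT]. That is, $G^\varepsilon(w+h/\varepsilon)\sim\Gamma_0(h)+\sum_{j\ge1}\varepsilon^j\Gamma_j(w;h)$ in $\mathbb D_\infty$, uniformly for bounded $h$, with coefficients smooth in $h$. Their condition (C2) says that $\Gamma_j$ has the parity of $j$ in $w$ when $h\in\mathcal K$.

**Theorem C.** *Assume $a\ne\Pi x$, (B2), and:*

- **(B1′)** *No minimizer is Goh, and all minimizers have the same corank $\kappa$.*
- **(B3′)** *Each $h\in\mathcal K$ has a multiplier $q$ such that $\|k\|^2>q\cdot D^2\psi(h)(k,k)$ for all nonzero $k\in\ker D\psi(h)\cap(T_h\mathcal K)^\perp$.*

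*Then*
$$\mathbb E[G^\varepsilon\delta_a(Y^\varepsilon)]\sim e^{-I/\varepsilon^2}\,\varepsilon^{-(n+n'+\kappa)}(c_0+c_1\varepsilon+c_2\varepsilon^2+\cdots).$$
*We have $c_0>0$ if $\Gamma_0|_{\mathcal K}$ is nonnegative and not identically zero. Under (C2) the odd coefficients vanish.*

The case $\kappa=0$ is exactly the main theorem of [IT], since (B3′) is then (B3) by [IT, (5.1)].

In step two, Theorem C applies with $n'=0$ to every sufficiently short arc of a normal geodesic, abnormal or not, because such an arc is the unique minimizer and has a small multiplier. On the abnormal lines of the free step-two group with three generators it gives $t^{-7/2}$, in agreement with [LMZ].

Section 8 shows that Theorem A fails without calmness, and that its expansion can vanish at a Goh minimizer. We do not claim that the $\alpha_j$ have a common denominator.

### Method

We slice time, as in Molchanov's method [Mo], but we use no asymptotics on the slices. We instead tilt each slice by a solution of the Hamilton–Jacobi equation and integrate over the tilts, using a logarithmic barrier. Calmness lets the tilts stay in a fixed ball. A related use of convexity on step-two groups is due to Li and Zhang [Li, LZ]. We then lift to a free nilpotent group, in the spirit of Rothschild and Stein, and resolve singularities as in Atiyah [At].

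## 2. Preliminaries

The map $h\mapsto\phi(h)$ is smooth, and weakly continuous on bounded sets. Hence $\mathcal K$ is compact, and so is
$$\mathcal R=\{\phi_s(h):0\le s\le1,\ \tfrac12\|h\|^2\le I+1\}.$$
Minimizers have constant speed $|\dot h|$.

We use a chart of $\mathcal N$ centred at $a$ and isometric at $a$. Computing densities in this chart changes $p_t(a)$ only by a positive constant.

In the compact case we embed $\mathcal M$ in some $\mathbb R^d$ and extend the $V_i$ and $\Pi$ by the nearest-point retraction. For analytic data, the chart and the embedding are taken analytic (Morrey–Grauert). Let $\mathcal R_\delta$ be the open $\delta$-neighbourhood of $\mathcal R$ in $\mathbb R^d$. For small $\delta>0$ we fix:

- *truncated fields* in $C_c^\infty(\mathbb R^d)$ that equal the $V_i$ on $\mathcal R_{5\delta}$, and on all of $\mathcal M$ in the compact case;
- a smooth map $\pi:\mathbb R^d\to\mathbb R^n$ with bounded derivatives, equal to $\Pi$ read in the chart on a neighbourhood $O$ of $\Pi^{-1}(a)$;
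- a Lipschitz function $\ell\ge0$ on $\mathbb R^d$, equal to $\operatorname{dist}(\Pi\,\cdot,a)$ on $\mathcal M$.

By the Freidlin–Wentzell upper bound, for small $t$,
$$\mathbb P(X^\varepsilon\text{ leaves }\mathcal R_\delta)\le e^{-(I+1/2)/t}. \tag{2.1}$$

In any dimension, $\varphi$ denotes a smooth probability density supported in the unit ball, and $\varphi_\rho$ is its rescaling to radius $\rho$. A *regular zero* of a map is a zero at which its differential is onto.

We use three known facts.

**(F1)** [KS1] Near $a$, we have $\|p_t\|_{C^k}\le C_kt^{-\nu_k}$ for $t\le1$. This is uniform over compact sets of starting points at which (H) holds.

**(F2)** [AS1; AS2, Ch. 20] Let $h\in\mathcal K$, $\eta\ne0$ and $\eta\cdot D\psi(h)=0$. If $\eta\cdot D^2\psi(h)$ has finite negative index, then $h$ is Goh.

**(F3)** [AS2, Ch. 20] A quadratic map $Q:\mathbb R^m\to\mathbb R^\kappa$ has a regular zero if $\eta\cdot Q$ has negative index at least $\kappa$ for every $\eta\ne0$.

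**Proof of Theorem B(i).** This is a variant of the Lipschitz theorem of Agrachev–Lee [AL]. Let $u_R$ minimize $\frac12\|u\|^2+R\operatorname{dist}(\psi(u),a)$.

If $a$ is not calm, this minimum is less than $I$ for every $R$. Thus $\psi(u_R)\ne a$ and $\psi(u_R)\to a$ as $R\to\infty$. Along a subsequence, $u_R$ converges weakly to some $h\in\mathcal K$. The norms converge, so the convergence is strong.

For large $R$, the distance to $a$ is smooth at $\psi(u_R)$. Its differentials $\eta_R$ subconverge to some $\eta\neq0$. Minimality gives
$$R^{-1}\langle u_R,\cdot\rangle+\eta_R\cdot D\psi(u_R)=0,$$
$$R^{-1}\|k\|^2+\eta_R\cdot D^2\psi(u_R)(k,k)\ge0\qquad(k\in\ker D\psi(u_R)).$$
The kernel has codimension at most $n$. In the limit, $\eta\cdot D\psi(h)=0$ and $\eta\cdot D^2\psi(h)$ has negative index at most $n$. By (F2), $h$ is Goh. ∎

If $a$ is calm, then every $h\in\mathcal K$ has a multiplier. Indeed, (1.1) applied to $h+sk$, with $k\in\ker D\psi(h)$ and $s\to0^\pm$, gives $\langle h,k\rangle=0$.

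## 3. An exact formula

Sections 3 and 5 use the hypotheses of Theorem A. Until Proposition 3.3 we work with the truncated fields.

By Gronwall's lemma there is $\Lambda$ such that the flow of any control of energy at most $I+1$, between any two times, is $\Lambda$-Lipschitz. Fix
$$R\ge\max\{\Lambda R_0\operatorname{Lip}(\ell),\ \Lambda(I+1)/\delta\},\qquad B=\{\lambda\in\mathbb R^d:|\lambda|<R\}.$$

Let $\tau=1/N$ with $N$ a large integer. The method of characteristics gives a smooth solution $S(s,z,\lambda)$ of
$$\partial_sS+\tfrac12\sum_{i\ge1}(V_iS)^2=0,\qquad S(\tau,z,\lambda)=\lambda\cdot z,$$
for $-\tau<s<2\tau$, $z\in\mathbb R^d$ and $|\lambda|<R+1$. Take $N$ so large that characteristics move less than $\delta$ in this time interval. Then $S$ is analytic for $z\in\mathcal R_{4\delta}$. Put $S_0=S(0,\cdot,\cdot)$.

Along a controlled trajectory, $\frac d{ds}S\le\frac12|\dot h|^2$, with equality exactly when $\dot h^i=V_iS$. So for trajectories starting at $z$,
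$$S_0(z,\lambda)=\max_h\Big(\lambda\cdot\phi_\tau(h)-\tfrac12\int_0^\tau|\dot h|^2\Big).$$
Hence $S_0$ is convex in $\lambda$. The optimal control ends at $\nabla_\lambda S_0$ and has energy $\lambda\cdot\nabla_\lambda S_0-S_0$.

The function $S_0(z,\lambda)-\frac t2\log(R^2-|\lambda|^2)$ has positive definite Hessian in $\lambda$ and tends to infinity at $\partial B$. Its gradient
$$T_t(z,\lambda)=\nabla_\lambda S_0(z,\lambda)+\frac{t\lambda}{R^2-|\lambda|^2}$$
is therefore a diffeomorphism from $B$ onto $\mathbb R^d$.

For $z=(z_1,\dots,z_N)$, $z_0=x$ and $\lambda=(\lambda_1,\dots,\lambda_N)\in B^N$, define
$$e_j=z_j-\nabla_\lambda S_0(z_{j-1},\lambda_j),\qquad\mu_j=\frac t{R^2-|\lambda_j|^2},$$
$$\Phi(z,\lambda)=\sum_j\big(\lambda_j\cdot z_j-S_0(z_{j-1},\lambda_j)\big),$$
$$W_t(z,\lambda)=\prod_j\varphi_t(e_j-\mu_j\lambda_j)\,\det\partial_\lambda T_t(z_{j-1},\lambda_j).$$
Since $e_j-\mu_j\lambda_j=z_j-T_t(z_{j-1},\lambda_j)$, a change of variables gives
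$$\int_{B^N}W_t(z,\lambda)\,d\lambda=1\qquad\text{for every }z. \tag{3.1}$$
Also,
$$t\,\partial_\lambda T_t=t\nabla^2_\lambda S_0+t\mu_j\,\mathrm{Id}+2\mu_j^2\lambda_j\lambda_j^{\mathsf T}. \tag{3.2}$$
For $z$ in a bounded set, the $\mu_j$ are bounded on the support of $W_t$. Hence $0\le W_t\le Ct^{-2dN}$ there.

**Lemma 3.1.** *On the support of $W_t$ we have $\Phi\ge I-R_0\ell(z_N)-Ct$. If moreover some $z_j\notin\mathcal R_\delta$, then $\Phi\ge I+1-Ct$.*

*Proof.* Let $h$ be the concatenation of the optimal controls for the pairs $(z_{j-1},\lambda_j)$. Then $\Phi=\frac12\|h\|^2+\sum\lambda_j\cdot e_j$. Since $|e_j-\mu_j\lambda_j|\le t$,
$$R|e_j|-\lambda_j\cdot e_j\le\mu_j|\lambda_j|(R-|\lambda_j|)+2Rt\le(1+2R)t .$$
Therefore
$$\Phi\ge\tfrac12\|h\|^2+R\sum_j|e_j|-Ct .$$
Both claims follow if $\frac12\|h\|^2>I+1$.

Otherwise $\phi_{j\tau}(h)\in\mathcal R$, and telescoping gives $|z_j-\phi_{j\tau}(h)|\le\Lambda\sum_l|e_l|$. The first claim follows from (1.1) and the choice of $R$. If some $z_j\notin\mathcal R_\delta$, then $\sum|e_l|\ge\delta/\Lambda$, which gives the second. ∎

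On the $j$th time slice put $S^\lambda(s,\cdot)=S(s-(j-1)\tau,\cdot,\lambda_j)$. Define the tilted process, started at $(x,0)$, by
$$dX^\lambda=\varepsilon\sum V_i\circ dw^i+\Big(tV_0+\sum(V_iS^\lambda)V_i\Big)ds,\qquad dA=\mathcal LS^\lambda(s,X^\lambda)\,ds. \tag{3.3}$$
Let $Z=(X^\lambda_{j\tau})_{j=1}^N$. Both $Z$ and $A_1$ are bounded by a deterministic constant.

**Proposition 3.2.** *For every bounded Borel function $f$,*
$$\mathbb Ef(X_1^\varepsilon)=\int_{B^N}\mathbb E\big[f(Z_N)\,W_t(Z,\lambda)\,e^{-\Phi(Z,\lambda)/t+A_1}\big]\,d\lambda .$$

*Proof.* Apply Itô's formula on each slice along $X^\varepsilon$. This gives
$$\frac1t\Phi\big((X^\varepsilon_{j\tau})_j,\lambda\big)-\int_0^1\mathcal LS^\lambda\, ds=\frac1\varepsilon\sum_i\int_0^1V_iS^\lambda\, dw^i-\frac1{2t}\sum_i\int_0^1(V_iS^\lambda)^2ds .$$
The exponential of the right side is the Girsanov density that turns $X^\varepsilon$ into $X^\lambda$. Insert (3.1) in the expectation and change measure for each $\lambda$. ∎

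By Lemma 3.1, Proposition 3.2 and (2.1), the original process satisfies
$$\mathbb P(\ell(X_1^\varepsilon)\le5t)\le Ct^{-2dN}e^{-I/t}. \tag{3.4}$$

**Proposition 3.3.** *There is $\nu$ such that $\sup_{|y|\le t}|\nabla p_t(y)|\le Ct^{-\nu}e^{-I/t}$ for small $t$.*

*Proof.* First, (H) holds at every point of $\mathcal R$. This is clear for its second alternative. For the first, the analytic module spanned by $\Sigma$ has locally finitely many generators $U_l$ and is stable under brackets with the $V_i$. So the vectors $J_s^{-1}U_l(\phi_s)$ solve a linear system of ODEs, and the rank of $\Sigma$ is constant along trajectories. If $\delta$ was chosen small enough, (F1) is therefore uniform for starting points in $\mathcal R_\delta\cap\mathcal M$.

Let $X'=X^\varepsilon_{1-t^3}$ and $\mathcal A=\{X'\in\mathcal R_\delta,\ \ell(X')\le4t\}$. The remaining time corresponds to time $t^4$ for $\mathcal L$. Starting in $\mathcal R_\delta$, the probability that $\ell$ changes by $t$ in that time is $O(e^{-c/t^2})$. By (3.4) and (2.1),
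$$\mathbb P(\mathcal A)\le Ct^{-2dN}e^{-I/t},\qquad\mathbb P(\mathcal A^c,\ \ell(X_1^\varepsilon)\le3t)\le Ce^{-(I+1/2)/t}.$$

Write $p_t=p'+p''$ for the contributions of $\mathcal A$ and $\mathcal A^c$. The Markov property and (F1) give $\|p'\|_{C^k}\le C_kt^{-4\nu_k}\mathbb P(\mathcal A)$. This handles $p'$, and shows that each $C^k$ norm of $p''$ is polynomially bounded in $1/t$.

For $0<\varrho\le t$, Taylor's formula and the equivalence of norms on polynomials give
$$\sup_{|y|\le t}|\nabla p''|\le C_k\big(\varrho^{-n-1}\|p''\|_{L^1(|y|\le2t)}+\varrho^{k-1}\|p''\|_{C^k}\big).$$
Take $\varrho=e^{-1/(4(n+1)t)}$ and $k$ large. The right side is $O(e^{-(I+1/4)/t})$. ∎

## 4. Two lemmas

Consider an equation in a Euclidean space, with fixed initial point $\zeta_0$ and a parameter $\theta$:
$$d\zeta=\varepsilon\sum_iU_i(\zeta)\circ dw^i+b(s,\zeta,\theta)\,ds .$$
On each closed time slice, assume that the coefficients are smooth and bounded with bounded derivatives. Assume also that, on each closed slice, they are analytic in $(s,\zeta,\theta)$ near the trajectory with $\varepsilon=0$ and $\theta=\theta_0$.

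**Lemma 4.1.** *For every $K$ there are a neighbourhood of $\theta_0$, random vectors $v(\theta)\in\mathbb R^m$, dilations $\Delta_\varepsilon v=(\varepsilon^{k_l}v_l)_l$ with integers $k_l\ge1$, and a smooth map $\mathcal P(\theta,u)$ that is analytic near $(\theta_0,0)$, with the following properties on that neighbourhood.*

*(a) $\mathbb E\big|(\zeta_{j\tau})_j-\mathcal P(\theta,\Delta_\varepsilon v(\theta))\big|\le C\varepsilon^{K+1}$.*

*(b) $v(\theta)$ has a density $\rho(\theta,\cdot)$, and $\theta\mapsto\rho(\theta,\cdot)$ is smooth with values in the Schwartz space.*

*Proof of (a).* Let $\Xi_s^\theta$ be the flow of $b$. The process $\tilde\zeta_s=(\Xi^\theta_s)^{-1}\zeta_s$ solves
$$d\tilde\zeta=\varepsilon\sum_i\tilde U_i(s,\tilde\zeta,\theta)\circ dw^i,\qquad \tilde U_i=(\Xi_s^\theta)^*U_i .$$
Its small-noise expansion is $\tilde\zeta=\zeta_0+\sum_{k=1}^K\varepsilon^k\zeta^{(k)}+O_{L^1}(\varepsilon^{K+1})$, uniformly in $\theta$. Each $d\zeta^{(k)}$ is a sum of terms
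$$\partial^\beta\tilde U_i(s,\zeta_0,\theta)\times(\text{monomial of weight }k-1\text{ in the }\zeta^{(l)})\circ dw^i,$$
where $\zeta^{(l)}$ has weight $l$.

Collect the finitely many derivatives $\partial^\beta\tilde U_i(s,\zeta_0,\theta)$ that occur into one vector $c(s,\theta)$. It is analytic on each closed slice. The ring of analytic germs at $(s_0,\theta_0)$ is Noetherian. So near that point there is a relation
$$\partial_s^Lc=\sum_{l<L}\beta_l(s,\theta)\,\partial_s^lc$$
with $L\ge1$ and scalar analytic coefficients $\beta_l$. Let $f_0,\dots,f_{L-1}$ be the fundamental solutions of this scalar equation. Then
$$c(s,\theta)=\sum_{l<L}c_l(\theta)f_l(s,\theta),$$
where the $c_l$ and $f_l$ are analytic and the Wronskian of the $f_l$ does not vanish.

By compactness, we can subdivide the slices into finitely many intervals on each of which such a representation holds. On one such interval, let $\mathfrak g$ be the free nilpotent Lie algebra of step $K$ on generators $E_{il}$. Starting from the identity, solve in its Lie group
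$$dg=\sum_i g\,\mathsf A_i(s)\circ dw^i,\qquad\mathsf A_i=\sum_lf_l(s,\theta)E_{il}.$$
The final value of $g$ is the truncated signature of the process $(\int f_l\,dw^i)_{i,l}$. Let $v(\theta)$ list the logarithms of these final values over all the intervals, with their natural grading.

By induction on $k$ and the shuffle identity, $\zeta^{(k)}_{j\tau}$ is a polynomial in $v$, homogeneous of weight $k$, with coefficients analytic in $\theta$. Summing over $k$ and applying $\Xi^\theta_{j\tau}$ defines $\mathcal P$ and proves (a).

*Proof of (b).* Different intervals are independent, so we consider one. The vector $v(\theta)$ lies in a finite sum of Wiener chaoses and is smooth in $\theta$ with values in $\mathbb D_\infty$.

For a unit covector $\eta$ and a smooth $\mathfrak g$-valued function $\mathsf B(s,\theta)$, put $y_{\mathsf B}(s)=\eta\cdot\operatorname{Ad}(g_s)\mathsf B(s,\theta)$. The trivialized differential of $\exp$ has determinant one. Hence the Malliavin determinant of $v$ equals that of the quadratic form
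$$\mathcal C(\eta)=\sum_i\|y_{\mathsf A_i}\|_{L^2}^2 .$$

Let $\mathcal S$ be the set of those $\mathsf B$ for which there is $\alpha>0$ such that
$$\mathbb P\big(\mathcal C(\eta)<\varrho,\ \|y_{\mathsf B}\|_{L^2}>\varrho^\alpha\big)=O(\varrho^\infty)$$
uniformly in $\eta$ and $\theta$. It is a module over the smooth functions and contains the $\mathsf A_i$. Itô's formula gives
$$dy_{\mathsf B}=\sum_iy_{[\mathsf A_i,\mathsf B]}\,dw^i+y_{\partial_s\mathsf B+\frac12\sum_i[\mathsf A_i,[\mathsf A_i,\mathsf B]]}\,ds .$$

Norris's lemma [Nu, Lemma 2.3.2] says that, outside an event of probability $O(\varrho^\infty)$, if such a process is polynomially small in $L^2$, then so are its drift and diffusion coefficients. Thus $\mathcal S$ is stable under $\operatorname{ad}\mathsf A_i$ and under $\partial_s$. It is therefore stable under every $\operatorname{ad}\partial_s^k\mathsf A_i$.

Since the Wronskian does not vanish, $\mathcal S$ contains the $E_{il}$ and is stable under $\operatorname{ad}E_{il}$. So $\mathcal S\supset\mathfrak g$. For an orthonormal basis of $\mathfrak g$,
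$$\sum_{\mathsf B}y_{\mathsf B}(s)^2\ge\|\operatorname{Ad}(g_s^{-1})\|^{-2},$$
and $\sup_s\|\operatorname{Ad}(g_s^{-1})\|$ has all moments. Hence $\mathbb P(\mathcal C(\eta)<\varrho)=O(\varrho^\infty)$ uniformly.

By [Nu, Lemma 2.3.1], all negative moments of $\det\mathcal C$ are bounded uniformly in $\theta$. Malliavin integration by parts now shows that $\mathbb Ee^{i\omega\cdot v(\theta)}$ and all its derivatives in $(\omega,\theta)$ decay rapidly in $\omega$. This proves (b). ∎

The second lemma is a form of a classical argument [At].

**Lemma 4.2.** *Let $U\subset\mathbb R^m\times\mathbb R$ be open and connected, with coordinates $(u,\varepsilon)$. Let $U_+\subset U$ be defined by $\varepsilon>0$ and finitely many analytic inequalities $b_j(u)>0$. Let $\mathsf r=(f_i/g_i)_{i\le k}$, where $f_i,g_i$ are analytic on $U$ and $g_i\ne0$ on $U_+$. Let $\Psi$ be a Schwartz function on $\mathbb R^{m+1}\times\mathbb R^k$, supported over a compact subset of $U$. Then*
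$$\mathcal J(\varepsilon)=\int1_{U_+}(u,\varepsilon)\,\Psi\big(u,\varepsilon,\mathsf r(u,\varepsilon)\big)\,du$$
*has a complete expansion as $\varepsilon\downarrow0$ in rational powers of $\varepsilon$ times polynomials in $\log\varepsilon$.*

*Proof.* Extended by zero, $\Psi$ is smooth on $U\times(\mathbb{RP}^1)^k$.

By Hironaka's theorem there is a proper analytic map $\tilde U\to U$, an isomorphism outside null sets, with the following property. Its Jacobian and the pullbacks of $\varepsilon$, $b_j$, $f_i$, $g_i$ and $f_i-g_i$ are locally monomials times units, unless they vanish identically. Then locally one of $f_i,g_i$ divides the other [BM, Lemma 4.7]. So $\mathsf r$ lifts to an analytic map $\tilde U\to(\mathbb{RP}^1)^k$, and $U_+$ lifts locally to a union of orthants.

Use a partition of unity near $\{\varepsilon=0\}$, and absorb the unit in $\varepsilon$ into a coordinate. For small $\varepsilon$, the measure $\mathcal J(\varepsilon)\,d\varepsilon$ becomes a finite sum of images of measures $\sigma(y)\,dy$ on $(0,\infty)^{m+1}$ under monomials $\varepsilon=y^\beta$. Here $\sigma\in C_c^\infty(\mathbb R^{m+1})$ and $\beta\ne0$.

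Integration by parts shows that $s\mapsto\int y^{s\beta}\sigma(y)\,dy$ is meromorphic, has poles only at the points $-l/\beta_i$ with $l$ a positive integer, and decays rapidly in vertical strips. Mellin inversion and a shift of contour give the expansion for almost every $\varepsilon$. Since $\mathcal J$ is continuous for $\varepsilon>0$, it holds for all $\varepsilon$. ∎

## 5. Proof of Theorem A

Coefficients in the scale $t^\alpha\log^mt$ are unique. So it suffices to show, for each $L$, that $e^{I/t}p_t(a)$ is a finite sum of such terms with rational $\alpha$, up to $O(t^L)$.

**Mollification.** Take an integer $M\ge L+\nu+1$. By Proposition 3.3,
$$p_t(a)=\mathbb E\,\varphi_{t^M}(Y^\varepsilon)+O(t^Le^{-I/t}).$$
By (2.1) we may pass to the truncated fields and apply Proposition 3.2.

**Cutoffs.** Choose a smooth function $\chi(z)$ with values in $[0,1]$ and compact support in $\{z\in\mathcal R_{2\delta}^N:z_N\in O\}$. Require it to equal $1$ near $\{z\in\overline{\mathcal R_\delta}^{\,N}:z_N\in\Pi^{-1}(a)\}$. By Lemma 3.1, inserting $\chi(Z)$ costs $O(e^{-(I+1/2)/t})$.

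The same lemma gives $(\Phi-I)/t\ge-C$ on the support of the integrand. Choose a Schwartz function $\beta$ with $\beta(y)=e^{-y}$ for $y\ge-C$. Choose $\sigma\in C_c^\infty(\mathbb R)$ equal to $1$ on the bounded ranges of $A_1$ and the $\mu_j$. Then
$$e^{I/t}p_t(a)=t^{-nM-2dN}\int_{B^N}\mathbb E\,F(Z,A_1,\lambda,\varepsilon)\,d\lambda+O(t^L),$$
where
$$F=\chi(z)\,\sigma(A)e^{A}\,\varphi\Big(\frac{\pi(z_N)}{t^M}\Big)\,\beta\Big(\frac{\Phi-I}t\Big)\prod_j\varphi\Big(\frac{e_j-\mu_j\lambda_j}t\Big)\,\sigma(\mu_j)\det(t\,\partial_\lambda T_t).$$
By (3.2), $F$ is bounded and is $Ct^{-M}$-Lipschitz in $(z,A)$, uniformly in $\lambda$.

**Localization in $\lambda$.** Fix $K$ so large that $\varepsilon^{K+1}t^{-(n+1)M-2dN}=O(t^L)$. By a partition of unity on the compact set $\overline B^N$, it suffices to treat a neighbourhood of one point $\lambda_0$. Let $\bar z$ be the value of $Z$ for $\lambda=\lambda_0$ and $\varepsilon=0$.

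If $\bar z\notin\operatorname{supp}\chi$, moment bounds for (3.3) show that a neighbourhood of $\lambda_0$ contributes $O(\varepsilon^\infty)$.

If $\bar z\in\operatorname{supp}\chi$, the noiseless trajectory stays in $\mathcal R_{3\delta}$, where (3.3) has analytic coefficients. Apply Lemma 4.1 with $\theta=(\lambda,\varepsilon)$, and replace $(Z,A_1)$ by the corresponding components of $\mathcal P(\theta,\Delta_\varepsilon v(\theta))$. The error is $O(t^L)$.

Substitute $u=\Delta_\varepsilon v$ and insert a cutoff equal to $1$ near $u=0$, at a cost of $O(\varepsilon^\infty)$. Up to an integer power of $\varepsilon$, what remains is
$$\iint_{\lambda\in B^N}\chi_1(\lambda,u,\varepsilon)\,F\big(\mathcal P(\theta,u),\lambda,\varepsilon\big)\,\rho(\theta,\Delta_{1/\varepsilon}u)\,du\,d\lambda,$$
where $\chi_1$ is smooth with small support.

Near $(\lambda_0,0,0)$, the quantities
$$\Delta_{1/\varepsilon}u,\qquad \frac{\pi(z_N)}{t^M},\qquad\frac{\Phi-I}t,\qquad\frac{e_j-\mu_j\lambda_j}t,\qquad\mu_j$$
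are quotients of analytic functions of $(\lambda,u,\varepsilon)$. Their denominators do not vanish for $\varepsilon>0$ and $\lambda\in B^N$. By (3.2) and Lemma 4.1(b), the integrand is a Schwartz function of these quotients, smooth and compactly supported in $(\lambda,u,\varepsilon)$. Lemma 4.2 completes the proof. ∎

## 6. The lower bound

From now on the coefficients are only smooth, and we use the truncated fields. Let $h\in\mathcal K$ be non-Goh, with multiplier $q$. Write $D\psi=D\psi(h)$, and let $P$ be the orthogonal projection onto its image. We have the usual expansion
$$y_\varepsilon(w):=\pi\big(X_1^\varepsilon(w+h/\varepsilon)\big)\sim\varepsilon g_1+\varepsilon^2g_2+\cdots .$$
Here $g_1=D\psi(w)$, so $P^\perp g_1=0$ and $q\cdot g_1=\langle h,w\rangle$. Also, $g_2(w+k)-\frac12D^2\psi(k,k)$ is affine in $k\in\mathcal H$.

Let $\xi(w)=\sum_i\int b_i\,dw^i\in\mathbb R^{n'}$, with smooth $b_i$, be such that $\xi$ maps $\ker D\psi$ onto $\mathbb R^{n'}$. In this section $n'\ge0$ is arbitrary. For a constant $C_0\ge0$ define
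$$F_\varepsilon=\big(\varepsilon^{-1}Py_\varepsilon+\varepsilon^{-2}P^\perp y_\varepsilon,\ \xi\big),$$
$$\Theta_\varepsilon=\varepsilon^{-2}q\cdot(y_\varepsilon-\varepsilon g_1)-C_0|y_\varepsilon/\varepsilon|^2-C_0|\xi|^2 .$$
Their limits at $\varepsilon=0$ are
$$F_0=(g_1+P^\perp g_2,\ \xi),\qquad\Theta_0=q\cdot g_2-C_0|g_1|^2-C_0|\xi|^2 .$$
For fixed $\varepsilon>0$,
$$\Theta_\varepsilon+\langle h,w\rangle/\varepsilon\ \text{ is a smooth function of }F_\varepsilon\text{ that vanishes at }0. \tag{6.1}$$

Let $\mathcal O_\varepsilon$ be the event that the shifted path stays in $\mathcal R_\delta$ and ends in $O$. Set
$$m(\varepsilon)=\liminf_{\rho\downarrow0}\rho^{-n-n'}\,\mathbb E\big[e^{\Theta_\varepsilon};\ |F_\varepsilon|<\rho,\ \mathcal O_\varepsilon\big].$$

**Lemma 6.1.** *We have $m(0)>0$ and $\liminf_{\varepsilon\downarrow0}m(\varepsilon)>0$.*

*Proof.* We follow the idea of the positivity criterion of Ben Arous and Léandre [BL].

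Put $\mathcal H_0=\ker D\psi\cap\ker\xi$. By (F2), for every unit $\eta\perp\operatorname{Im}D\psi$, the form $\eta\cdot D^2\psi$ has infinite negative index on $\mathcal H_0$. By compactness of the unit sphere, there is a finite-dimensional $\mathcal E_0\subset\mathcal H_0$ on which all these indices are at least $\kappa(h)$. By (F3), the quadratic map $Q=\frac12P^\perp D^2\psi|_{\mathcal E_0}$ has a regular zero. Put $\mathcal E=\mathcal E_0\oplus\mathcal H_0^\perp$, which is finite-dimensional.

Solutions of SDEs depend smoothly on parameters [Ku]. So $(\varepsilon,k)\mapsto(F_\varepsilon,\Theta_\varepsilon)(w+k)$ has an almost surely smooth version on $\mathbb R\times\mathcal E$.

Choose $k_1\in\mathcal H_0^\perp$ with $(g_1,\xi)(w+k_1)=0$. As $T\to\infty$,
$$T^{-2}P^\perp g_2(w+k_1+Tk)\to Q(k)\quad\text{in }C^1_{\rm loc}(\mathcal E_0).$$
Regular zeros persist under such convergence. Hence $k\mapsto F_0(w+k)$ almost surely has a regular zero in $\mathcal E$.

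Averaging the Cameron–Martin formula over $k\in\mathcal E$ gives
$$\mathbb Ef(w)=\mathbb E\int_{\mathcal E}f(w+k)\,\varpi_w(k)\,dk\qquad(f\ge0),$$
with $\varpi_w$ positive and continuous. Apply this to the expectation defining $m(\varepsilon)$. By the implicit function theorem at the regular zero, the inner integral is at least $c(w)\rho^{n+n'}$ whenever $\varepsilon,\rho\le c(w)$, for some $c(w)>0$. Fatou's lemma, first in $\rho$ and then in $\varepsilon$, finishes the proof. ∎

**Proof of Theorem B(ii).** Take $n'=0$ and $C_0=0$. Shift by $h/\varepsilon$ and use (6.1). Since $\det(\varepsilon P+\varepsilon^2P^\perp)=\varepsilon^{n+\kappa(h)}$, we obtain
$$p_t(a)\ge c\,e^{-I/t}\varepsilon^{-n-\kappa(h)}m(\varepsilon).$$
Now apply Lemma 6.1. ∎

## 7. Proof of Theorem C

Let $\mathbf W$ be the Brownian rough path. Let $\|\mathbf W\|_*$ be $1$ plus its homogeneous Besov norm, which has a Gaussian tail. We use two tools from [IT] whose proofs do not use (B1) or (B3).

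**(R1)** [IT, §3.3] Uniformly for bounded $h$, the expansion of $y_\varepsilon$ holds in $\mathbb D_\infty$ and $|g_k|\le C_k\|\mathbf W\|_*^k$. When $\varepsilon\|\mathbf W\|_*\le1$,
$$\Big|y_\varepsilon-\sum_{j<k}\varepsilon^jg_j\Big|\le C_k(\varepsilon\|\mathbf W\|_*)^k.$$

**(R2)** [IT, §6, Lemma 7.1, §8] Prescribe a rough-path neighbourhood of each point of $\mathcal K$. There are finitely many cutoffs $\chi_\nu(\varepsilon\mathbf W)\ge0$, each supported in one of these neighbourhoods, whose sum is $1$ near $\mathcal K$. They satisfy (C1) and (C2), and
$$\mathbb E\big[(1-\textstyle\sum\chi_\nu)G^\varepsilon\delta_a(Y^\varepsilon)\big]=O(e^{-(I+c)/t})\quad\text{for some }c>0.$$

So it suffices to expand $\mathbb E[\chi G^\varepsilon\delta_a(Y^\varepsilon)]$ for a cutoff $\chi$ supported close to one minimizer $h_0$.

### Step 1. Coordinates and exponential integrability

Choose $\xi$ as in Section 6 so that it is an isomorphism on $T_{h_0}\mathcal K$. Parametrize $\mathcal K$ near $h_0$ by $h_\theta$, with $\xi(h_\theta)=\theta$.

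By Theorem B(i), every minimizer has a multiplier. Since the corank is constant, $P$ is smooth in $\theta$, and the multiplier of $h_0$ given by (B3′) extends to a smooth family of multipliers $q_\theta$. All estimates below are uniform for $\theta$ near $\theta_0=\xi(h_0)$.

Let $\mathcal Q(k)=\|k\|^2-q_\theta\cdot D^2\psi(h_\theta)(k,k)$. Differentiating $\langle h_\theta,k\rangle=q_\theta\cdot D\psi(h_\theta)k$ in $\theta$ shows that $T\mathcal K$ is $\mathcal Q$-orthogonal to $\ker D\psi$. So at $\theta_0$, (B3′) makes $\mathcal Q$ positive on $\ker D\psi\cap\ker\xi$. It is coercive there, because $D^2\psi$ is Hilbert–Schmidt.

For $C_0$ large and $\theta$ near $\theta_0$, it follows that
$$\mathcal Q(k)+2C_0|D\psi\,k|^2+2C_0|\xi(k)|^2\ge c\|k\|^2\qquad(k\in\mathcal H).$$
Thus $\Theta_0$ is a Wiener polynomial of degree two with $D^2\Theta_0\le(1-c)\,\mathrm{Id}$. Consequently $e^{\Theta_0}$ is bounded in $L^p$ for some $p>1$.

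Put $\mathcal U_\varepsilon=\{\varepsilon\|\mathbf W\|_*\le\gamma\}$. By (R1), $|\Theta_\varepsilon-\Theta_0|\le C\gamma\|\mathbf W\|_*^2$ on $\mathcal U_\varepsilon$. For small $\gamma$, Hölder's inequality gives $p'>1$ with
$$\sup_\varepsilon\mathbb E[e^{p'\Theta_\varepsilon};\ \mathcal U_\varepsilon]<\infty. \tag{7.1}$$

### Step 2. Uniform non-degeneracy

**Claim.** *For small $\gamma$, the inverse Malliavin matrix of $F_\varepsilon$, multiplied by $1_{\mathcal U_\varepsilon}$, has all moments bounded uniformly in $\varepsilon$.*

Let $X$ and $J$ be the shifted solution and its Jacobian. Put
$$T_i^\varepsilon(s)=d\pi(X_1)J_1J_s^{-1}V_i(X_s),$$
and define $T^\varepsilon_{ji}$ in the same way with $[V_j,V_i]$ in place of $V_i$. Below, $\mathcal Z$ denotes random variables with all moments uniformly bounded. It may change from line to line.

Let $\omega$ be the largest of the sup norms of $T_i^\varepsilon-T_i^0$ and $T_{ji}^\varepsilon-T_{ji}^0$. Then $\omega\le\varepsilon\mathcal Z$. By Lyons' continuity theorem, $\omega$ is uniformly small on $\mathcal U_\varepsilon$ when $\gamma$ is small.

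Take a unit vector $\eta=(\eta_1+\eta_2,\eta_3)$, with $\eta_1\in\operatorname{Im}P$ and $\eta_2\perp\operatorname{Im}P$. The Malliavin derivative of $\eta\cdot F_\varepsilon$ has density
$$u_i(s)=(\eta_1+\eta_2/\varepsilon)\cdot T_i^\varepsilon(s)+\eta_3\cdot b_i(s).$$
We have $\eta_2\cdot T_i^0\equiv0$. Differentiating in $s$ gives $\eta_2\cdot\sum_jT^0_{ji}\dot h^j=0$.

Apply Itô's formula to $J_s^{-1}V_i(X_s)$. The only term of $du_i$ with a factor $1/\varepsilon$ is $\varepsilon^{-1}\eta_2\cdot\sum_jT_{ji}^\varepsilon\dot h^j\,ds$. Its coefficient is bounded by $C\omega/\varepsilon\le\mathcal Z$. Kolmogorov's criterion therefore gives
$$\Big|u_i(s')-u_i(s)-\sum_ju'_{ij}(s)(w^j_{s'}-w^j_s)\Big|\le\mathcal Z|s'-s|^{0.9},\qquad u'_{ij}=(\varepsilon\eta_1+\eta_2)\cdot T^\varepsilon_{ji},$$
with $\mathcal Z$ independent of $\eta$.

Brownian motion is Hölder rough [HP]. Precisely, for all $s$, all $\varrho\le\frac12$ and all unit vectors $e$, there is $s'$ with $|s'-s|\le\varrho$ and $|e\cdot(w_{s'}-w_s)|\ge\varrho^{0.6}/\mathcal Z$. Hence
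$$\|u'\|_\infty\le\mathcal Z\big(\varrho^{-0.6}\|u\|_\infty+\varrho^{0.3}\big).$$
The $0.4$-Hölder seminorm of $u$ is at most $\mathcal Z$. Interpolating between this seminorm and $L^2$, and optimizing in $\varrho$, gives an absolute constant $\alpha\in(0,1)$ such that
$$\|u'\|_\infty\le\mathcal Z\|u\|_{L^2}^\alpha\qquad\text{when }\|u\|_{L^2}\le1. \tag{7.2}$$

Since $h_\theta$ is not Goh, $\max_{i,j}\|\eta_2\cdot T_{ji}^0\|_\infty\ge c|\eta_2|$. On $\mathcal U_\varepsilon$, for small $\gamma$, this yields
$$|\eta_2|\le C(\varepsilon+\|u'\|_\infty).$$
Since $(D\psi,\xi)$ maps $\mathcal H$ onto $\operatorname{Im}P\times\mathbb R^{n'}$, we also have
$$c(|\eta_1|+|\eta_3|)\le\|u\|_{L^2}+C\omega+C|\eta_2|\frac\omega\varepsilon\le\|u\|_{L^2}+C\omega+\mathcal Z\|u'\|_\infty .$$

Add the last two estimates and use (7.2). When $\|u\|_{L^2}\le1$, we get
$$1\le C(\varepsilon+\omega)+\mathcal Z\|u\|_{L^2}^\alpha .$$
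For small $\gamma$ the first term is at most $\frac12$ on $\mathcal U_\varepsilon$. So $\|u\|_{L^2}\ge1/\mathcal Z$ there, for every $\eta$. This proves the claim. By Fatou's lemma, $F_0$ is non-degenerate as well.

### Step 3. The expansion

Put $\Psi_\varepsilon=(\chi G^\varepsilon)(w+h_\theta/\varepsilon)\,e^{\Theta_\varepsilon}$. If the support of $\chi$, $|\theta-\theta_0|$ and $\varepsilon$ are small, then $\Psi_\varepsilon$ vanishes off $\mathcal U_\varepsilon$.

By (7.1), there is $p''>1$ such that all Malliavin derivatives of $\Psi_\varepsilon$ are bounded in $L^{p''}$. Taylor's formula for the exponential gives a complete expansion of $\Psi_\varepsilon$ in $L^{p''}$, with coefficients in $e^{\Theta_0}\mathbb D_\infty$.

Let $f_\varepsilon(\theta,\zeta)=\mathbb E[\Psi_\varepsilon e^{i\zeta\cdot F_\varepsilon}]$. By Step 2 and Malliavin integration by parts, $f_\varepsilon$ decays rapidly in $\zeta$, uniformly in $\varepsilon$. Non-degeneracy is needed only on $\mathcal U_\varepsilon$, because $\Psi_\varepsilon$ and its derivatives vanish elsewhere. Moreover, for every $L$,
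$$f_\varepsilon=\sum_{j<L}\varepsilon^ja_j(\theta,\zeta)+O\big(\varepsilon^L(1+|\zeta|)^L\big).$$
The $a_j$ decay rapidly because $F_0$ is non-degenerate. Splitting the $\zeta$-integral at $|\zeta|=\varepsilon^{-1/2}$ shows that
$$\mathbb E[\Psi_\varepsilon\delta_0(F_\varepsilon)]=(2\pi)^{-n-n'}\int f_\varepsilon\,d\zeta$$
has a complete expansion in powers of $\varepsilon$.

Finally, write
$$\mathbb E[\chi G^\varepsilon\delta_a(Y^\varepsilon)]=\lim_{\rho\downarrow0}\int\mathbb E\big[\chi G^\varepsilon\varphi_\rho(Y^\varepsilon,\varepsilon\xi-\theta)\big]\,d\theta .$$
Only $\theta$ near $\theta_0$ contribute, because $\xi$ is continuous in the sup norm. Shift by $h_\theta/\varepsilon$ and use (6.1). This gives
$$\mathbb E[\chi G^\varepsilon\delta_a(Y^\varepsilon)]=e^{-I/t}\varepsilon^{-(n+n'+\kappa)}\int\mathbb E[\Psi_\varepsilon\delta_0(F_\varepsilon)]\,d\theta,$$
and the expansion follows.

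The contribution of $\chi$ to $c_0$ is
$$\int\chi(h_\theta)\,\Gamma_0(h_\theta)\,\mathbb E[e^{\Theta_0}\delta_0(F_0)]\,d\theta,$$
and the expectation here is positive by Lemma 6.1.

Under (C2), the substitution $(\varepsilon,w)\mapsto(-\varepsilon,-w)$ preserves the formal series of $\Psi_\varepsilon$. It changes that of $F_\varepsilon$ by a fixed orthogonal map, which preserves $\delta_0$. So the odd coefficients vanish. ∎

## 8. The role of the hypotheses

In both examples $\mathcal M=\mathbb R^2$ with coordinates $(u,y)$, $r=1$, the fields are affine, and (H) holds.

**Theorem A fails without calmness.** Take
$$V_1=\partial_u+2(u-1)\partial_y,\quad V_0=-u\,\partial_y,\quad\Pi(u,y)=y,\quad x=(0,1),\quad a=0 .$$
Then $\psi(h)=(h_1-1)^2$ and $I=\frac12$. Explicitly,
$$Y^\varepsilon=(U-1)^2-tU/2-t^{3/2}U',$$
where $U\sim N(0,t)$ and $U'\sim N(0,\frac1{12})$ are independent. The equation $(u-1)^2=tu/2$ has a root $u_t=1-\sqrt{t/2}+O(t)$. Integrating over $|U-u_t|\le t$ gives
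$$e^{I/t}p_t(0)\ge c\,e^{1/\sqrt{2t}},$$
which grows faster than every power of $1/t$.

**The expansion can vanish at a Goh minimizer.** Take $V_1=\partial_u$, $V_0=u\,\partial_y$, $\Pi=\mathrm{id}$, $x=(0,0)$ and $a=(1,0)$. Then $I=\frac12$, and (1.1) holds with $R_0=1$. The minimizer is Goh, and
$$p_t(a)=\frac{\sqrt3}{\pi t^2}\,e^{-2/t}.$$
So every $Q_j$ in Theorem A is zero.
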